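\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{Claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Invariant line fields and bounded orbits]{Entire functions have no invariant line fields on bounded Julia orbits}
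\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Entire functions can have wandering domains, and their Julia sets can carry invariant line fields. It was recently shown that the first phenomenon cannot occur on bounded orbits. We prove the same for the second: no entire function has an invariant line field on the points of its Julia set with bounded orbit. No assumption is made on the singular values, the growth, or the recurrence of critical points.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $f\colon\C\to\C$ is a transcendental entire function or a polynomial of degree at least two. We write $F(f)$ for its \emph{Fatou set}, where the iterates $f^n$ are locally normal, $J(f)$ for its \emph{Julia set} $\C\setminus F(f)$, and $K(f)$ for the set of points with bounded orbit. For background we refer to \cite{Ber}. An \emph{invariant line field} on a set $A$ is a measurable function $\mu\colon E\to\{w:|w|=1\}$, where $E\subset A$ has positive area and $f(E)\subset E$, such that
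\begin{equation}\label{eq:inv}
\mu(f(z))\,\overline{f'(z)}=\mu(z)\,f'(z)
\end{equation}
for almost every $z\in E$.

Wandering domains and invariant line fields on the Julia set are the two sources of quasiconformal deformations that are not accounted for by periodic Fatou components. Polynomials have no wandering domains, by Sullivan's theorem \cite{Sul}, and it is a central conjecture that their Julia sets carry no invariant line fields \cite{MSS,McM}. Eremenko and Lyubich \cite{EL} used approximation theory to show that both objects exist for transcendental functions. Their examples, and all later ones, use unbounded orbits. It is natural to ask whether this is necessary, that is, whether the freedom of transcendental functions can be exploited inside a bounded set.

For wandering domains this was a long-standing question. Pardo-Sim\'on and Sixsmith \cite{PS} constructed a wandering domain whose orbit is \emph{nearly bounded}: it lies in a bounded domain for a set of times of density one. Bounded orbits were then excluded by Prochorov, Rempe and Waterman \cite{PRW}, by Drach, Pardo-Sim\'on and U\v{c}akar \cite{DPU}, and by Ye \cite{Ye2}, all building on Ye's hyperbolic area method \cite{Ye1}.

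In this paper we answer the question for line fields. The area method excludes bounded wandering sets of positive area on whose orbit $f$ is injective \cite{PRW,Lim}, but it leaves recurrent and non-injective dynamics untouched. Such dynamics can occupy positive area, both for polynomials \cite{BC,AL} and on hedgehogs of holomorphic germs \cite{Bis}. Earlier results on the absence of line fields assume control of the singular values or of their orbits; see, for example, \cite{McM,Shen,Rem,RvS}. Our main result needs no such control.

\begin{thm}\label{main}
Let $f$ be a transcendental entire function, or a polynomial of degree at least two. Then there is no invariant line field on $J(f)\cap K(f)$.
\end{thm}

Together with the theorem on wandering domains, this locates all quasiconformal deformations of bounded orbits.

\begin{cor}\label{c1}
Let $h\colon\C\to\C$ be quasiconformal, and suppose that $h\circ f\circ h^{-1}$ is entire. Then $\bar\partial h=0$ at almost every point of $K(f)$ whose orbit does not enter an attracting basin, a parabolic basin or a Siegel disc.
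\end{cor}

For a polynomial we have $J(f)\subset K(f)$. So the theorem contains the conjecture above as a special case, and hence, by \cite[Corollary 4.10]{McM}, the density of hyperbolicity in the quadratic family. A general entire function presents a further difficulty: its singular values may fill the plane, and its inverse branches may leave every bounded set. We show that, along bounded orbits of length $m$, all obstructions to continuing inverse branches are nevertheless detected by $O(m)$ points (Lemma~\ref{lem:X}).

\begin{remark}
Theorem~\ref{main} fails for nearly bounded orbits. Apply the construction in \cite[Section 3]{PS} to a Jordan domain $U$ whose boundary has positive area. It makes every iterate univalent near $\overline U$, and the sets $f^n(\overline U)$ follow an itinerary that is not eventually periodic, so they are pairwise disjoint. Any line field on $\partial U\subset J(f)$ can therefore be pushed forward to an invariant one.
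\end{remark}

Several ideas used below have precedents. Rescaling at a point of almost continuity of a line field, and looking for a non-affine symmetry, is the method of McMullen \cite{McM} and Shen \cite{Shen}. That finitely many singular values have a finite cost, also locally, is the principle of \cite{Ye1,PRW,DPU}, although we do not use hyperbolic area. The count in Section~\ref{sec:engine} is in the spirit of a lemma of Benjamini and Schramm \cite{BS}, and the polygons in Section~\ref{sec:flow} resemble P\'erez-Marco's quasi-invariant curves \cite{PM}.

\section{Preliminaries}

\subsection{Notation}
The open disc with centre $a$ and radius $r$ is $D(a,r)$, and $\ii=\sqrt{-1}$. The \emph{valence} of a function $\phi$ on a set $A$ is the supremum over $w$ of the number of solutions of $\phi=w$ in $A$, counted with multiplicity. A map $x\mapsto\alpha x+b$ is \emph{real-affine} if $\alpha$ is real and non-zero; here $b\in\C$. Constants $C$ never depend on the index $i$ of a sequence. We use Koebe's theorems and Hurwitz's theorem freely.

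\subsection{Function theory}

\begin{lem}\label{lem:rep}
An open set $U$ meeting $J(f)$ contains a repelling periodic point, and the valence of $f^n$ on $U$ tends to infinity.
\end{lem}
\begin{proof}
The first statement is classical \cite[Theorem 4]{Ber}. At such a point there is an entire linearising function $\Psi$, with $\Psi(\lambda x)=f^q(\Psi(x))$, $|\lambda|>1$ and $\Psi'(0)\ne0$. It is transcendental, as $f^q$ is not affine, so it has infinite valence. The second statement follows.
\end{proof}

\begin{lem}\label{lem:val}
Let $\phi_i$ be non-constant holomorphic functions on a convex domain $D\ni x_0$, whose valences are bounded on each compact subset. Then, along a subsequence, there are $s_i>0$ such that $(\phi_i-\phi_i(x_0))/s_i$ converges locally uniformly to a non-constant function.
\end{lem}
\begin{proof}
Let $s_i$ be the maximum of $|\phi_i-\phi_i(x_0)|$ on a small disc about $x_0$. By Cartwright's theorem \cite[Chapter 2]{Hay}, a $p$-valent function on the unit disc is bounded on each compact subset in terms of $p$ and its first $p+1$ Taylor coefficients. Apply this on an exhaustion of $D$.
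\end{proof}

We use the following facts on a closed polar set $\Lambda$; see \cite{Ran,Car}. It does not separate any domain, and almost every circle with a given centre avoids it. Each compact part of it lies in the $-\infty$ set of a non-trivial subharmonic function on $\C$. It is removable for square integrable holomorphic functions.

\begin{lem}\label{lem:polar}
Suppose that, for each $n$, a compact set is covered by $N_n$ closed discs of radius $2^{-n}$, where $(N_n)$ is non-decreasing and $\liminf N_n/n<\infty$. Then the set is polar.
\end{lem}
\begin{proof}
For any probability measure on the set, the pairs of points at distance at most $2^{1-n}$ have product measure at least $1/N_n$. Since $\sum 1/N_n=\infty$, the logarithmic energy is infinite.
\end{proof}

\subsection{Inverse branches along bounded orbits}
Fix $R>0$.

\begin{lem}\label{lem:X}
There is $C>0$, and for each $m\ge1$ a set $X_m$ of at most $Cm$ points, with the following property. Suppose that $k\le m$, that $y,f(y),\dots,f^k(y)\in\overline{D(0,R+1)}$, and that $D(f^k(y),100s)\cap X_m=\emptyset$, where $s\le1/2$. Then there is a univalent branch of $f^{-k}$ on $D(f^k(y),s)$ sending $f^k(y)$ to $y$.
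\end{lem}
\begin{proof}
Let $U=D(0,R+3)$, and let $V$ be the finite set of images of the critical points in $U$. Since $f$ is not constant on any continuum, there is $\eta>0$ with the following property: if $|y|\le R+1$ and $W\ni f(y)$ is a compact set of diameter at most $\eta$, then the component of $f^{-1}(W)$ containing $y$ lies in $D(y,1)$. Define
\[
\lambda(w)^2=\sum_{k=0}^m\ \sum_{y\in U,\ f^k(y)=w}|(f^k)'(y)|^{-2}.
\]
By a change of variables, $\int_\C\lambda^2=(m+1)\operatorname{area}(U)$. Call a dyadic square \emph{heavy} if the integral of $\lambda^2$ over it is at least $\eta^2/40$. Each heavy square contains a minimal heavy square, and the minimal ones do not overlap, so there are $O(m)$ of them. Let $X_m$ consist of their centres together with $V\cup f(V)\cup\dots\cup f^{m-1}(V)$.

Let $w=f^k(y)$ be as in the statement. The disc $D(w,2s)$ is covered by four dyadic squares contained in $D(w,100s)$, and none of them is heavy. By the Cauchy--Schwarz inequality, there is a closed disc $W_0$ centred at $w$, with radius in $[s,2s]$, such that $\int_{\partial W_0}\lambda\,|dw|\le\eta$. As $\lambda\ge1$ on $U$, we have $\diam W_0\le\eta$.

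Suppose that, for some $l<k$, the branch of $f^{-l}$ along the orbit of $y$ maps $W_0$ univalently onto a set $W_l$ of diameter at most $\eta$. Then $W_l\cap V=\emptyset$, because $W_0\cap f^l(V)=\emptyset$. The component $W_{l+1}$ of $f^{-1}(W_l)$ containing $f^{k-l-1}(y)$ lies in $U$, so it is mapped univalently onto $W_l$. The length of $\partial W_{l+1}$ is then at most $\int_{\partial W_0}\lambda\,|dw|\le\eta$. The result follows by induction.
\end{proof}

\begin{lem}\label{lem:cont}
Let $k_i\le m_i$, and let $y_i,\dots,f^{k_i}(y_i)$ be orbits in $D(0,R+\frac12)$. Let $A_i(w)=(w-w_i)/s_i$, and suppose that
\[
\max_{0\le l\le k_i}\ \frac{s_i}{|(f^l)'(f^{k_i-l}(y_i))|}\to0 .
\]
Suppose also that $A_i(X_{m_i})$ converges to a closed set $\Lambda\subset\C$, in the local Hausdorff sense, and that $A_i(f^{k_i}(y_i))\to w_0\in\C\setminus\Lambda$. Given a path in $\C\setminus\Lambda$ starting at $w_0$, the branch of $(A_i\circ f^{k_i})^{-1}$ through $y_i$ continues along it for all large $i$. It is univalent on discs centred on the path whose radius depends only on the path and on $\Lambda$.
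\end{lem}
\begin{proof}
Cover the path by a finite chain of discs that are small compared with their distance to $\Lambda$, and apply Lemma~\ref{lem:X} to each in turn. By Koebe's theorem, the intermediate orbit points move by $o(1)$ along the chain. So they remain in $D(0,R+1)$.
\end{proof}

\subsection{Counting}
The next lemma is the familiar farthest-point ordering of a finite set.

\begin{lem}\label{lem:net}
On a finite set $X\subset\C$ there is a function $\rho\colon X\to(0,\infty]$ such that, for all $t>0$, the set $\{\rho\ge t\}$ is $t$-separated and is within distance $t$ of every point of $X$. In particular, if $x,x'\in X$ and $|x-x'|=d>0$, then some $x''\in X\cap D(x,2d)$ has $d/4\le\rho(x'')\le2d$.
\end{lem}
\begin{proof}
List $X$ so that each point is as far as possible from its predecessors, and let $\rho$ be this distance. For the last statement take points of $\{\rho\ge d/4\}$ near $x$ and $x'$, and choose the one with the smaller value of $\rho$.
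\end{proof}

A family of pairs $(y_k,s_k)\in\C\times(0,\infty)$ is \emph{$M$-sparse} if, for all $w\in\C$ and $s>0$, at most $M$ indices satisfy both $|y_k-w|\le s$ and $s\le s_k\le2s$. Moving each $y_k$ by $O(s_k)$, and changing each $s_k$ by a bounded factor, only alters the constant $M$.

\section{Proof of Theorem~\ref{main}}

Suppose that $\mu$ is an invariant line field on $E\subset J(f)\cap K(f)$. Passing to a forward invariant subset of positive area, we may assume that $E\subset D(0,R)$, that \eqref{eq:inv} holds everywhere on $E$, and that $E$ contains no critical or periodic points. We call $z\in E$ \emph{good} if it is a density point of $E$ at which $\mu$ is approximately continuous. Almost every point of $E$ is good, and images of good points are good. We write $z_k=f^k(z)$.

\subsection{Behaviour near a good point}
Given a good point $z$ and radii $r_i\to0$, we set
\[
\phi_{n}(x)=\phi_{i,n}(x)=f^n(z+r_ix).
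\]
A sequence of times $(n_i)$ is \emph{regular} on a convex domain $D$ if the valences of the functions $\phi_{i,n_i}$ are bounded on each compact subset of $D$. Lemma~\ref{lem:val} then provides, along a subsequence, a non-constant \emph{limit} $F$ and a \emph{scale} $s_i$. Conversely, such convergence implies regularity. If $(n_i)$ is regular and $k_i\le n_i$, then $(k_i)$ is regular.

\begin{lem}\label{lem:flat}
The following hold.
\begin{enumerate}[(a)]
\item If $\phi_{i,k_i}\circ\beta_i=\phi_{i,l_i}$ on a disc, where the holomorphic maps $\beta_i$ converge to a non-constant map $\beta$, then $\beta$ is real-affine. In particular, if $F$ is a limit and $F(x)=F(x')$ at non-critical points, then $F\circ\beta=F$ near $x$ for a real-affine $\beta$ with $\beta(x)=x'$.
\item If $(n_i)$ is regular on $D$ and $A\subset D$ is compact, then $\max_{k\le n_i}\diam\phi_{k}(A)\to0$. For large $i$, all these sets lie in $D(0,R+\frac12)$.
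\item Every limit on $\C$ has one of the forms
\[
Ax+B,\qquad A(x-x_0)^2+B,\qquad Ae^{\alpha x}+B,\qquad A\cos(\alpha(x-x_0))+B .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(a) Extend $\mu$ by zero. The functions $\mu(z+r_ix)$ tend locally in measure to the constant $\mu(z)$. So \eqref{eq:inv} gives $\overline{\beta'}=\beta'$, and $\beta'$ is a real constant.

(b) Let $k_i\le n_i$, and take a limit with scale $s_i$. It is injective on some disc. Hence there are discs of radius comparable to $s_i$ in which the proportion of area occupied by $E$ tends to one. If $s_i\not\to0$, then, as $E$ is bounded, $E$ has full measure in some disc. That disc lies in $J(f)$, and yet the iterates are bounded on it, which is absurd. So $s_i\to0$. The last statement follows since $z+r_iA$ is within $o(r_i)$ of $E$.

(c) Let $\Gamma$ be the group of real-affine maps that preserve $F$. As $F$ is entire and non-constant, $\Gamma$ consists of maps $\pm x+b$, and its translations form a discrete group of rank at most one. By (a), $F$ is injective on $\C/\Gamma$. This gives the four forms.
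\end{proof}

\subsection{Setting and idea of proof}
For a good point $z$, let $T(z,r)$ be the largest $n$ such that $f^n$ is injective on $D(z,r)$. It is finite by Lemma~\ref{lem:rep}. A \emph{return} at scale $r$ consists of integers $k\ge0$ and $j\ge1$ with $k+j\le T(z,r)$, and a holomorphic map $\gamma\colon D(z,r/2)\to D(z,r)$, such that
\[
f^{k+j}=f^k\circ\gamma .
\]
Note that this identity persists when $k$ is increased. Let $\eps(z,r)$ be the infimum of $\sup|\gamma-\id|/r$ over all returns at scale $r$, with $\eps(z,r)=2$ if there are none.

\begin{lem}\label{lem:sparse}
If $\eps(z,r)\ge\eps_1>0$, then the pairs $(z_k,r|(f^k)'(z)|)$, $0\le k\le T(z,r)$, are $M$-sparse, where $M$ depends only on $\eps_1$.
\end{lem}
\begin{proof}
For the indices counted by given $w$ and $s$, the maps $x\mapsto(f^k(z+rx)-w)/s$ lie in a fixed compact family of univalent functions on the unit disc. Among sufficiently many of them, two are close enough to give a return with $\sup|\gamma-\id|<\eps_1r$.
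\end{proof}

In a rough sense, the proof is as follows. During $m$ steps, inverse branches are obstructed by only $O(m)$ points. If a disc then has about $m$ further images that are sparse, most of these images see very few obstructions. The line field turns this into control of the forward map on a larger domain.

\begin{proposition}\label{prop:engine}
Let $z$ be good, $r_i\to0$, and let $B$ be a disc with centre $x_0$ in a convex domain $D$. Let $a_i\le b_i$, and let $I_i\subset[b_i,\,a_i+C\#I_i]$ be non-empty sets of times. Suppose that $\phi_k$ is injective on $B$ for $k\in I_i$, and that the pairs $(\phi_k(x_0),|\phi_k'(x_0)|)$, $k\in I_i$, are $M$-sparse, with $M$ independent of $i$. If $(a_i)$ is regular on $D$, then so is $(b_i)$.
\end{proposition}

Sparseness fails when there are returns close to the identity, as happens near a hedgehog. We show that such returns cannot disappear as the scale decreases, and also that they cannot be present at all small scales. Set $L=1000$.

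\begin{proposition}\label{prop:dich}
If $z$ is good, then either $\eps(z,L^{-n})\to0$ or $\liminf_{n\to\infty}\eps(z,L^{-n})>0$.
\end{proposition}

\begin{proposition}\label{prop:flow}
If $z$ is good, then $\eps(z,L^{-n})$ does not tend to zero.
\end{proposition}

We first deduce the theorem from these three results.

\begin{proof}[Proof of Theorem~\ref{main}, using Propositions~\ref{prop:engine}--\ref{prop:flow}]
Let $G_M$ be the set of good points $z$ such that, for all $r<1/M$, the pairs in Lemma~\ref{lem:sparse} are $M$-sparse. By that lemma and Propositions~\ref{prop:dich} and~\ref{prop:flow}, every good point lies in some $G_M$. Fix $M$, and a good point $z$ at which $G_M$ has outer density one. We work at $z$ with $r_i=2^{-i}$, where $i\to\infty$ along various subsequences.

If $\phi_{e_i}$ is injective on a disc, then the points of that disc corresponding to $G_M$ accumulate at its centre. So the times up to $e_i$ satisfy the sparseness hypothesis of Proposition~\ref{prop:engine}. Any regular sequence is injective on some disc along a subsequence, and we obtain the following.
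\begin{itemize}
\item[$(*)$] Let $a_i\le b_i\le e_i$ and $e_i-a_i\le C(e_i-b_i+1)$. If $(a_i)$ is regular on $D$, and $(e_i)$ is regular on some disc in $D$, then $(b_i)$ is regular on $D$.
\end{itemize}

Let $S_i$ be the least $n$ such that $f^n$ has valence at least three on $D(z,2^{-i})$. Then $S_i$ is finite and non-decreasing, and tends to infinity. Put $t_i=S_{i+1}-S_i$ and $t_i^*=\max_{l\le i}t_l$. Suppose that $0<t_i^*\le Ct_i$ along a sequence. For each fixed $l$, apply $(*)$ with $D=D(0,2^l)$, $a_i=S_{i-l}-1$ and $e_i=S_{i+1}-1$. This shows that
\begin{equation}\label{eq:bal}
0<t_i^*\le Ct_i\quad\Longrightarrow\quad \bigl(S_i+\lfloor t_i/2\rfloor\bigr)\text{ is regular on }\C .
\end{equation}
By Lemma~\ref{lem:flat}(c), the limits are exponential or cosine maps. It remains to exclude these.

Let $q$ be the number of critical points in $\overline{D(0,R+1)}$, and let $d$ bound the local degrees of $f$ there. Choose $h\ge2$ with $2^{h-1}>d^2$, and set $H=2h(2q+1)$. For large $k$, let $\varrho_k$ be the infimum of the radii of discs about $z$ on which $f^k$ has valence at least three. We call $k$ a \emph{pass} at the critical point $c$ if
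\[
|z_k-c|\le2\diam f^k(D(z,2\varrho_k)).
\]
Let $p_i$ be the least difference between two passes in $[S_{i-H},S_i)$ at the same critical point, with $p_i=0$ if there is no such pair.

\begin{Claim}\label{cl:tower}
Suppose that $n_i\ge S_i$ and that $(n_i)$ is regular on $\C$. Then $p_i\to\infty$, and $p_{i-H}\ge p_i$ for large $i$. If also $n_i<S_{i+1}$, then $n_i-S_i<3p_i$ for large $i$.
\end{Claim}
\begin{subproof}
Consider sequences of times $k\in[S_{i-2H}-1,n_i]$, with limits $F_k$ and scales $s_k\to0$. We pass to subsequences freely. Let $k<n_i$. If the distance from $z_k$ to the critical points, divided by $s_k$, tends to infinity, then $F_{k+1}$ is an affine image of $F_k$. Otherwise it is an affine image of $(F_k-c')^{d'}$, where $c'$ is the rescaled position of a critical point and $2\le d'\le d$. Since the limits have valence at least three from time $S_{i-2H}$ on, every $F_k$ has one of the two periodic forms in Lemma~\ref{lem:flat}(c). Let $\omega_k$ be the modulus of its primitive period. The definition of $S_l$ gives
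\begin{equation}\label{eq:period}
\omega_{S_l-1}\ge2^{i-l}\quad\text{and}\quad\omega_{S_l}\le2^{i-l+1},\qquad i-2H\le l\le i .
\end{equation}

In the second case above, comparing frequencies shows that $c'$ is the constant term $B$ of $F_k$, and that $\omega_{k+1}=\omega_k/d'$. Now $B$ is the mean of $F_k$ over a period, so it lies in the convex hull of the image of a period segment. Thus, for $k<n_i$ and large $i$, the time $k$ is a pass at $c$ exactly when $|z_k-c|=O(s_k)$. Each pass at least halves the period, so the number of passes is bounded.

Conversely, if $k<k'$ and $\omega_{k'}<\omega_k$, then there is a pass in $[k,k')$. Indeed, two points of a bounded set are identified by $\phi_{k'}$ and not by $\phi_k$. At the last time $\kappa$ when their images differ, $f$ is not injective on a disc of radius $O(s_\kappa)$ about $z_\kappa$, so a critical point lies within $O(s_\kappa)$.

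By \eqref{eq:period}, there is therefore a pass in $[S_l-1,S_{l+2})$. Also $S_{l+h}\ge S_l+2$, since two steps divide the period by at most $d^2$. So every interval $[S_l,S_{l+2h})$ in our range contains a pass. Hence each of $[S_{i-2H},S_{i-H})$ and $[S_{i-H},S_i)$ contains three passes at one critical point. If $p_i$ were bounded along a subsequence, that critical point would be periodic, and so superattracting. As the orbit of $z\in J(f)$ accumulates on it, this is impossible.

Next we show that if $k$ and $k+p$ are passes at $c$, and $k+2p<n_i$, then $k+2p$ is a pass at $c$. The image of $F_k$ contains arbitrarily large circles. So, by the maximum principle, $f^p$ maps any disc $D(c,O(s_k))$ into a disc $D(z_{k+p},O(s_{k+p}))$, and likewise with $k+p$ in place of $k$. If $s_{k+p}=o(s_k)$, then $f^p$ maps $D(c,s_k)$ into itself, although this disc contains $z_{k+p}\in J(f)$. Hence $s_k=O(s_{k+p})$, and $\phi_k(D(0,1))\subset D(c,O(s_{k+p}))$. Applying $f^p$ gives $\phi_{k+p}(D(0,1))\subset D(z_{k+2p},O(s_{k+2p}))$. So $|z_{k+2p}-c|=O(s_{k+2p})$, as required.

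Two passes at $c$ thus start an arithmetic progression of passes that continues up to $n_i$. Consider such a progression with difference $p_{i-H}$. If two of its terms lie in $[S_{i-H},S_i)$, then $p_i\le p_{i-H}$. Otherwise this interval has length less than $2p_{i-H}$, and its three passes give the same conclusion. Finally, if $n_i<S_{i+1}$, then $\omega_{n_i}\ge1/2$, while $\omega_{S_i}\le2$. So $[S_i,n_i)$ contains at most two passes, and $n_i-S_i<3p_i$.
\end{subproof}

If $(t_i)$ is bounded, then \eqref{eq:bal} applies along the indices with $t_i\ge1$. But then $p_i\le Ht_i^*$ is bounded, contrary to Claim~\ref{cl:tower}. So $(t_i)$ is unbounded.

There is $i_0$ such that, for all $i\ge i_0$,
\begin{equation}\label{eq:up}
p_{i+H}\ge t^*_{i+H}/6\quad\Longrightarrow\quad p_{i-H}\ge p_i .
\end{equation}
Indeed, the hypothesis gives $S_{i+H}-S_i\ge t^*_{i+H}/6$, so some $l\in[i,i+H)$ has $t_l\ge t_l^*/(6H)$. Along any sequence of such $i$, the times $S_i\le S_l$ are regular on $\C$ by \eqref{eq:bal}, and Claim~\ref{cl:tower} applies.

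Now take a large index $I$ with $t_I=t_I^*$. By \eqref{eq:bal} and Claim~\ref{cl:tower}, we have $p_{I-H}\ge p_I\ge t_I/6$. Applying \eqref{eq:up} to $i=I-H,I-2H,\dots$ in turn, we find $l\le i_0+H$ with $p_l\ge t_I/6$. Since $t_I$ can be arbitrarily large, this is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:engine}}\label{sec:engine}
It suffices to show that every subsequence has a further subsequence along which some choice of $n_i\in I_i$ is regular on $D$. Let $m_i=\lceil C\#I_i\rceil$, let $X=X_{m_i}$ be as in Lemma~\ref{lem:X}, and let $\rho$ be as in Lemma~\ref{lem:net}. For $k\in I_i$ write $y_k=\phi_k(x_0)$ and $s_k=|\phi_k'(x_0)|$.

\begin{Claim}\label{cl:polar}
Along a subsequence, we can choose $n_i\in I_i$ so that $(X-y_{n_i})/s_{n_i}$ converges to a closed polar set $\Lambda$.
\end{Claim}
\begin{subproof}
For $A,n\in\N$, set
\[
c_k(A,n)=\#\{x\in X:\ |x-y_k|\le As_k,\ \ 2^{-n}s_k\le\rho(x)<s_k\}.
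\]
By sparseness, each $x$ is counted for at most $CA^2n$ indices $k$. Since $\#X\le C\#I_i$, the mean of $c_k(A,n)$ over $k\in I_i$ is at most $CA^2n$.

Choose $k\in I_i$ uniformly at random. The laws of the integer arrays $c_k$ are tight in the product topology, so along a subsequence they converge to a law satisfying the same bound on the means. By Fatou's lemma, almost every array $c$ for this law has $\liminf_n c(A,n)/n<\infty$ for all $A$. Fix such an array in the support. By a diagonal argument, there are $n_i\in I_i$ such that, for each $(A,n)$, we have $c_{n_i}(A,n)=c(A,n)$ for all large $i$.

Pass to a subsequence along which the limit $\Lambda$ exists. By Lemma~\ref{lem:net}, the set $\Lambda\cap\overline{D(0,A-2)}$ is covered by $CA^2+c(A,n)$ closed discs of radius $2^{-n}$. Now apply Lemma~\ref{lem:polar}.
\end{subproof}

Let $F_i=(\phi_{n_i}-y_{n_i})/s_{n_i}$. We may assume that $F_i$ converges on $B$, and that $(a_i)$ has a limit $P$ on $D$. Write $P_i\to P$ for the normalised maps, so that $F_i=H_i\circ P_i$, where $H_i$ is $f^{n_i-a_i}$ in rescaled coordinates. Let $\Omega$ be the component containing $B$ of the set of points of $D$ near which the $F_i$ are uniformly bounded. By Vitali's theorem, $F_i$ converges on $\Omega$ to a non-constant function $F$. We must show that $\Omega=D$.

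Suppose not. By the maximum principle, no point of $\partial\Omega\cap D$ is surrounded by a small circle lying in $\Omega$. So $\partial\Omega\cap D$ has no isolated points, and the complement of $\Omega$ is non-polar near each of them. Choose a disc $\Delta\Subset D$ that meets $\partial\Omega$, and near whose closure $P$ is injective. Let $O$ be a component of $\Omega\cap\Delta$.

\begin{Claim}\label{cl:cluster}
There are $x_l\in O$ with $x_l\to b\in\partial O\cap\Delta$ and $F(x_l)\to w_0\in\C\setminus\Lambda$.
\end{Claim}
\begin{subproof}
Otherwise all cluster values of $F|_O$ at $\partial O\cap\Delta$ lie in $\Lambda\cup\{\infty\}$. Take a circle about $0$ that avoids $\Lambda$. There is a disc $\Delta'\subset\Delta$, centred on $\partial O$, in which $F|_O$ omits this circle. On a component $O'$ of $O\cap\Delta'$, one of $F$ and $1/F$ is bounded; call it $\widetilde F$. Its cluster values at $\partial O'\cap\Delta'$ lie in a compact polar set. Let $u\not\equiv-\infty$ be subharmonic on $\C$ and equal to $-\infty$ on that set. Then $u\circ\widetilde F$, extended by $-\infty$, is subharmonic on $\Delta'$. It is $-\infty$ on the non-polar set $\Delta'\setminus\Omega$, and hence everywhere. This is impossible, as $\widetilde F$ is open.
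\end{subproof}

We may assume that $F'(x_l)\ne0$. By Lemmas~\ref{lem:cont} and~\ref{lem:flat}(b), the germ $P\circ F^{-1}$ defined by $x_l$ continues along every path in $\C\setminus\Lambda$. Each continuation is a limit of inverse branches of $H_i$, and is univalent on discs whose radius does not depend on $l$. Let $W$ be a small disc about $w_0$. The branch on $W$ omits $P(b)$, since otherwise the $F_i$ would be bounded near $b$. It takes the value $P(x_l)$, which tends to $P(b)$. By Koebe's theorem, these branches tend to the constant $P(b)$ as $l\to\infty$, and so do their continuations along any fixed path.

Composing with $(P|_\Delta)^{-1}$, we obtain branches $G_l\colon W\to O$ of $F^{-1}$ with the following property. Along any fixed path in $\C\setminus\Lambda$, for all large $l$, the branch $G_l$ continues as a branch of $F^{-1}$ with values in $O$.

Fix one of these branches, $G$. By Lemma~\ref{lem:flat}(a), $G_l=\beta_l\circ G$ with $\beta_l$ real-affine, and $\beta_l'\to0$. Hence $G$ continues along every path in $\C\setminus\Lambda$. By the same lemma, its monodromy is a group $\Gamma$ of real-affine maps. Each $\beta_l$ belongs to $\Gamma$, because $G(w_0)$ can be joined to $G_l(w_0)$ in $O$ while avoiding $F^{-1}(\Lambda)$ and the critical points of $F$. Moreover,
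\begin{equation}\label{eq:inj}
\text{two continuations of $G$ that take the same value are the same germ,}
\end{equation}
as we see by applying $F\circ\beta_l$ with $l$ large.

In particular the sets $\beta(G(W))$, $\beta\in\Gamma$, are pairwise disjoint. Fix a contraction $\beta_l\in\Gamma$, with fixed point $p$. If $\Gamma$ contained a non-trivial translation, conjugation by $\beta_l$ would give arbitrarily small ones. So it contains none. Thus $\Gamma$ is abelian and fixes $p$, and by \eqref{eq:inj} the continuations of $G$ omit $p$.

It follows that $\psi=G'/(G-p)$ is a single-valued holomorphic function on $\C\setminus\Lambda$. Over each point we can choose a value of $G$ in a fixed fundamental annulus $\mathcal A$ of $\beta_l$, and by \eqref{eq:inj} this choice is injective. Hence
\[
\int_{\C\setminus\Lambda}|\psi|^2\le\int_{\mathcal A}|x-p|^{-2}<\infty .
\]
As $\Lambda$ is polar, $\psi$ extends to a square integrable entire function, and so $\psi=0$. This contradiction completes the proof. \qed

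\subsection{Proof of Proposition~\ref{prop:dich}}
We use an absolute constant $\delta\le1/64$, fixed in Claim~\ref{cl:good}, and a constant $\eps_*>0$ that is sufficiently small in terms of $\delta$. If the proposition fails, then there are $\eps_1\in(0,\eps_*)$ and $r_i\to0$ with
\[
\eps(z,Lr_i)<\eps_1\le\eps(z,r_i).
\]
So, in the coordinate $x$, there are $k_i$, $j=j_i$ and maps $\gamma_i$ on $D(0,L/2)$ with $|\gamma_i-\id|\le L\eps_*$, such that $\phi_{k_i+j}$ is injective on $D(0,L)$ and
\begin{equation}\label{eq:rel}
\phi_{k+j}=g\circ\phi_k=\phi_k\circ\gamma_i\quad\text{for }k\ge k_i,\qquad\text{where }g=f^j .
\end{equation}
Put $T_i=T(z,r_i)$ and $s_k=|\phi_k'(0)|$. By Lemma~\ref{lem:sparse}, the pairs $(z_k,s_k)$, $k\le T_i$, are $M$-sparse. By Lemma~\ref{lem:flat}(a), we may assume that $\gamma_i\to\gamma$, where $\gamma(x)=\lambda x+\sigma$ and $\lambda$ is real and close to $1$. Since $\eps(z,r_i)\ge\eps_1$, we have $\gamma\ne\id$.

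Suppose first that $\gamma$ has a fixed point $p\in D(0,L/10)$. If $\lambda<1$, then $\gamma_i$ maps $D(p,L/8)$ into itself, and \eqref{eq:rel} gives $z\in F(f)$. So $\lambda>1$. We call this the \emph{disc case}.

Otherwise, after a rotation, $\sigma>0$ and $|\lambda-1|\le\sigma/100$. We call this the \emph{trapezoid case}. On $D(0,10)$ the function
\[
v(x)=\frac{\Im x}{1+(\lambda-1)\Re x/\sigma}
\]
is invariant under $\gamma$. Its level sets lie on lines through the fixed point of $\gamma$, or on horizontal lines if $\lambda=1$. For $1/2\le h\le3$, let $Q(h)$ be the trapezoid $\{|\Re x|<h,\ |v(x)|<h\}$.

\begin{Claim}\label{cl:step}
Let $Q=D(p,L/8)$ in the disc case, and $Q=Q(h)$ with $2\le h\le3$ in the trapezoid case. Let $\kappa=\kappa_i\ge k_i+j$. If, on each compact subset of $Q$, the map $\phi_\kappa$ is injective for all large $i$, then the same is true of $\phi_{\kappa+j}$.
\end{Claim}
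\begin{subproof}
Note that $\kappa\le T_i$. For $k\in I_i=[\kappa+7j,\kappa+8j)$ we have $\phi_k=\phi_{k-8j}\circ\gamma_i^8$, with $k-8j\le T_i$. So Proposition~\ref{prop:engine} applies with $B=D(0,1/2)$, and $\kappa+7j$ is regular on $Q$. By \eqref{eq:rel}, $\kappa$ is regular on the convex domain $Q^+=Q\cup\gamma(Q)\cup\dots\cup\gamma^7(Q)$. Any limit $F$ is injective on $Q$, and it suffices to show that it is injective on $\gamma(Q)$.

If it is not, there are distinct $x,x'\in\gamma(Q)$ and a real-affine $\beta$ with $\beta(x)=x'$ and $F\circ\beta=F$ near $x$. Exchanging $x$ and $x'$ if necessary, the slope $\alpha$ of $\beta$ satisfies $|\alpha|\le1$. Let $\beta_l=\gamma^l\beta\gamma^{-l}$, for $0\le l\le3$. Applying $g^l$ before passing to the limit shows that $F\circ\beta_l=F$ near $\gamma^l(x)$. So this identity holds throughout the convex set $C_l=Q^+\cap\beta_l^{-1}(Q^+)$.

Put $\xi=\gamma^2(x)$, $\xi'=\gamma^2(x')$ and $e=\gamma(\xi)-\xi$. The difference $\tau=\beta_3-\beta_2$ is the constant $\gamma(\xi')-\xi'-\alpha e$, so $|\tau|<1$. If $\tau=0$, then $\beta$ commutes with $\gamma$. In that case $\gamma^{-1}(x)\in C_0$ and $F(\gamma^{-1}(x))=F(\gamma^{-1}(x'))$, contradicting injectivity on $Q$. So $\tau\ne0$.

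At least one of the points
\[
\beta_2(\gamma(\xi))=\xi'+\alpha e,\qquad\beta_3(\xi)=\gamma(\xi')-\alpha e
\]
lies in $Q^+$. In the disc case both do. In the trapezoid case both have real parts in the range of $Q^+$, and the wedge or strip $\{|v|<h\}$ is mapped into itself by one of the translations $\pm\alpha e$. Hence $C_2\cap C_3\ne\emptyset$. It follows that $F(\,\cdot+\tau)=F$ on an open subset of the convex set $Q^+\cap(Q^+-\tau)$, which contains $0$. So $F(\tau)=F(0)$, again contradicting injectivity on $Q$.
\end{subproof}

In the disc case, let $\kappa$ be the last of the times $k_i+j,k_i+2j,\dots$ at which $\phi_\kappa$ is injective on $Q$. By two applications of Claim~\ref{cl:step}, $\phi_{\kappa+2j}=\phi_{\kappa+j}\circ\gamma_i$ is injective on compact subsets of $Q$. Since $Q\Subset\gamma(Q)$, the map $\phi_{\kappa+j}$ is injective on $Q$ for large $i$, which is a contradiction.

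From now on we are in the trapezoid case. Here Claim~\ref{cl:step} can be used only a bounded number of times, so we also need a quantitative estimate. Let $Z=g-\id$. For $k_i+j\le k\le T_i$, let $d_k$ be the largest radius such that $|Z'|\le\delta$ on $D(z_k,d_k)$, and set $N_k=d_k/s_k$. By \eqref{eq:rel} and Koebe's theorem, if $\eps_*$ is small enough, then
\begin{equation}\label{eq:Z}
N_k\ge1/16,\qquad|Z(z_k)|\le\delta s_k\le d_k/4,\qquad|Z'(z_k)|\le\delta/2 .
\end{equation}

\begin{Claim}\label{cl:sum}
For large $i$ we have $\sum_kN_k^{-3}\le Cj$.
\end{Claim}
\begin{subproof}
Let $X=X_j\cup g(X_j)$, with $\rho$ as in Lemma~\ref{lem:net}. We show that there is $C$ such that, for large $i$ and each $k$, either $d_k\ge1/C$ or there is $x\in X$ with
\begin{equation}\label{eq:assign}
|x-z_k|\le Cd_k\quad\text{and}\quad d_k/C\le\rho(x)\le Cd_k .
\end{equation}
This suffices. By sparseness, a given $x$ satisfies \eqref{eq:assign} for $O(4^l)$ indices with $N_k\asymp2^l$, so it contributes $O(1)$ to the sum. The indices with $d_k\ge1/C$ contribute $O(\sum s_k^3)$, which is $O(1)$ by sparseness and Lemma~\ref{lem:flat}(b).

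Suppose that there is no such $C$. By Lemma~\ref{lem:net}, there is then a sequence of pairs $(i,k)$ with $d_k\to0$ such that $(X-z_k)/d_k$ converges to a set with at most one point. By \eqref{eq:Z}, $d_k\to0$ forces $j\to\infty$.

For $l\le j$, the map $f^l$ is injective on $D(z_k,d_k)$. Since $g$ commutes with $f^l$ and maps $D(z_k,d_k/4)$ into $D(z_k,d_k)$, it is injective on $f^l(D(z_k,d_k/4))$. This set contains a disc about $z_{k+l}\in J(f)$ of radius comparable to $d_k|(f^l)'(z_k)|$. By Lemma~\ref{lem:rep}, these radii tend to zero, uniformly in $l$. So Lemma~\ref{lem:cont} applies to $g$.

In the coordinate $(w-z_k)/d_k$, we may assume that $g$ converges on the unit disc to a univalent map $g_\infty$. Its inverse continues along every path that avoids a certain point $p$, as a limit of inverse branches of $g$. As $g$ is single-valued, two continuations that take the same value are the same germ. So the inverse is an injective holomorphic function of $\log(w-p)\in\C$, or of $(w-p)^{1/n}\in\C\setminus\{0\}$ for some $n\ge1$. The maximum principle rules out a pole. Thus $g$ converges on all of $\C$, and
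\[
g_\infty(w)=p+e^{Aw+B}\quad\text{or}\quad g_\infty(w)=p+(Aw+B)^n .
\]
The map $g_\infty$ is not affine, because $|g_\infty'-1|$ is at most $\delta/2$ at $0$ and equals $\delta$ somewhere on the unit circle. So its inverse is singular at $p$, and $p$ is a limit of points of $X_j$. Then $g_\infty(p)$ is a limit of points of $g(X_j)$, and hence $g_\infty(p)=p$. This leaves only $g_\infty(w)=p+A(w-p)^n$, with $n\ge2$ and $|p|\ge1$. But then $|g_\infty'(0)|=n|g_\infty(0)-p|/|p|\ge3/2$, contrary to \eqref{eq:Z}.
\end{subproof}

We next adapt the trapezoids to $\gamma_i$. Let $\widetilde\gamma_i$ equal $\gamma_i$ on $D(0,10)$ and $\gamma$ outside $D(0,20)$, with $\widetilde\gamma_i\to\gamma$ in $C^1$. Fix $n$ such that $\gamma^{-n}(D(0,10))$ is disjoint from $D(0,20)$. The maps $\chi_i=\widetilde\gamma_i^{\,n}\circ\gamma^{-n}$ tend to the identity in $C^1$, and satisfy $\chi_i\circ\gamma=\gamma_i\circ\chi_i$ on $D(0,9)$. Set $Q_i(h)=\chi_i(Q(h))$. If $x\in Q_i(h)$, then at least one of the points $\gamma_i^{\pm1}(x)$ lies in $Q_i(h)$, and both are at distance at least $\sigma/2$ from $x$.

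\begin{Claim}\label{cl:good}
There is $A_0$ such that the following holds for large $i$. If $k\ge k_i+j$, $2\le h\le3$, $\phi_k$ is injective on $Q_i(h)$ and $N_k\ge A_0$, then $\phi_{k+j}$ is injective on $Q_i(h-N_k^{-4})$.
\end{Claim}
\begin{subproof}
Let $t=N_k^{-4}$. As $g$ is injective on $D(z_k,d_k)$, it suffices to show that this disc contains $\phi_k(Q_i(h'))$ for $h'=h-t$. For $h'=1/2$ this follows from Koebe's theorem, if $A_0$ is large. Suppose that it holds for some $h'\in[1/2,h-t]$.

Let $x\in Q_i(h')$ and $y=\phi_k(x)$, and set $d(x)=\min\{\sigma/2,\dist(x,\partial Q_i(h))\}$. Let $y'$ be the image under $\phi_k$ of one of the points $\gamma_i^{\pm1}(x)$ that lies in $Q_i(h')$. By \eqref{eq:rel}, either $g(y)=y'$ or $g(y')=y$, and so $|y-y'|\le2|Z(y)|$. By injectivity, $y'\notin\phi_k(D(x,d(x)))$. Koebe's theorem and \eqref{eq:Z} now give
\[
|\phi_k'(x)|\le\frac{8|Z(y)|}{d(x)}\le\frac{8\delta\,(s_k+|y-z_k|)}{d(x)} .
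\]
Each point of $Q_i(h')$ is joined to $0$ by a path in $Q_i(h')$ along which
\[
\int\frac{|dx|}{d(x)}\le C_1\Bigl(\frac1\sigma+\log\frac1t\Bigr),
\]
where $C_1\ge1$ is an absolute constant. We fix $\delta=1/(64C_1)$. Integrating along the path, we get
\[
s_k+|y-z_k|\le e^{1/(8\sigma)}N_k^{1/2}s_k\le d_k/2,
\]
provided that $A_0$ is large. By continuity, we can therefore increase $h'$ up to $h-t$.
\end{subproof}

By Claim~\ref{cl:sum}, there is $\kappa\in[k_i+j,k_i+2j)$ such that $\sum N_k^{-3}\le C_2$, where the sum is over the times $k=\kappa,\kappa+j,\ldots$ up to $T_i$, and $C_2$ does not depend on $i$. By \eqref{eq:rel}, $\phi_\kappa$ is injective on $Q_i(3)$. Fix $A\ge\max\{A_0,4C_2\}$ and $t=1/(4C_2A^3)$. By Claim~\ref{cl:step} and compactness, the following holds for large $i$, all $h\in[2,3]$ and all $k\ge k_i+j$: if $\phi_k$ is injective on $Q_i(h)$, then $\phi_{k+j}$ is injective on $Q_i(h-t)$.

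Now follow the progression. At the times with $N_k<A$, of which there are at most $C_2A^3$, we decrease $h$ by $t$. At the other times we decrease it by $N_k^{-4}$, using Claim~\ref{cl:good}. The total decrease is at most $1/2$. So $\phi_k$ is injective on $Q_i(5/2)\supset D(0,1)$ for some $k>T_i$. This contradicts the definition of $T_i$, and completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:flow}}\label{sec:flow}
Suppose that $\eps(z,L^{-n})\to0$. For large $n$, choose returns $(k_n,j_n,\gamma_n)$ at scale $L^{-n}$ with $\sup|\gamma_n-\id|=o(L^{-n})$.

\begin{Claim}\label{cl:back}
There is $k$ such that $f^{k+j_n}=f^k\circ\gamma_n$ for all large $n$.
\end{Claim}
\begin{subproof}
Take $k=k_{n_0}$, with $n_0$ large, and use induction on $n\ge n_0$. Write $(j,\gamma)$ and $(j',\gamma')$ for the data at $n$ and $n+1$. Suppose that $k\le l<k_{n+1}$ and that $f^{l+1+j'}=f^{l+1}\circ\gamma'$. Applying $f^{j-1}$, and using the identity for $\gamma$ on both sides, we obtain $f^{l+j'}\circ\gamma=f^l\circ\gamma\circ\gamma'$. So, near $z$,
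\[
f^{l+j'}=f^l\circ\gamma\gamma'\gamma^{-1}.
\]
Since $f^{l+1}$ is injective on $D(z,L^{-n-1})$, it follows that $\gamma\gamma'\gamma^{-1}=\gamma'$ near $z$. Hence $f^{l+j'}=f^l\circ\gamma'$, and we can descend from $k_{n+1}$ to $k$.
\end{subproof}

Replace $z$ by the good point $z_k$. Then, for each $\eps>0$, there is $r_0\le\eps$ such that for every $r\le r_0$ some iterate $f^n$, $n\ge1$, satisfies $|f^n-\id|\le\eps^2r$ on $D(z,r)$. In what follows $\eps\to0$ along a sequence, and $o(1)$ refers to this limit.

Let $j\ge1$ be minimal such that $|f^j-\id|\le\eps r$ on $D(z,r)$ for some $r\le r_0$. Put $g=f^j$, $Z=g-\id$ and $\sigma=|Z(z)|$. As $z$ is not periodic, $\sigma>0$ and $j\to\infty$.

\begin{Claim}\label{cl:poly}
There is a Jordan domain $\Delta$, bounded by an oriented polygon through $z$, such that $|Z'|=o(1)$ on $\overline\Delta$, and such that $Z\ne0$ and $\arg(dw/Z(w))=o(1)$ along $\partial\Delta$.
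\end{Claim}
\begin{subproof}
Choose $j'$ with $|f^{j'}-\id|\le\eps^{3/2}\sigma$ on $D(z,\eps^{-1/2}\sigma)$. Then $j'>j$, by minimality. For $0\le k<j'$, the map $f^k$ is injective on $D(z,\eps^{-1/2}\sigma/2)$. So it is asymptotically affine on discs $D(z,O(\sigma))$, uniformly in $k$. On these discs $g$ is asymptotically a translation of length $\sigma$. Since the iterates commute, we deduce that
\[
|Z'|=o(1)\ \text{ on }D(z_k,10|Z(z_k)|),\qquad z_{k+j'}-z_k=o(|Z(z_k)|).
\]
Let $k^+\in[0,j')$ be the residue of $k+j$ modulo $j'$. It follows that $z_{k^+}-z_k=(1+o(1))Z(w)$ for all $w$ on the segment from $z_k$ to $z_{k^+}$. The orbit of $0$ under the permutation $k\mapsto k^+$ gives a closed chain of such segments through $z$. Erasing loops, we obtain a simple closed polygon through $z$. The bound on $Z'$ extends to its interior by the maximum principle.
\end{subproof}

We assume that $\partial\Delta$ is positively oriented; in the other case the upper half-plane below is replaced by the lower one. By the argument principle, $Z$ has exactly one zero in $\Delta$. The residue theorem shows that $P=\oint_{\partial\Delta}dw/Z$ satisfies $|P|\to\infty$, and we have $\arg P=o(1)$. The function
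\[
\Theta(w)=\exp\Bigl(\frac{2\pi\ii}{P}\int_z^w\frac{du}{Z(u)}\Bigr)
\]
is holomorphic on $\overline\Delta$, and its argument increases strictly through $2\pi$ along $\partial\Delta$. So $\Theta$ is univalent. The map $\Phi(\zeta)=\Theta^{-1}(e^{2\pi\ii\zeta/P})$ is therefore defined above a Lipschitz graph through $0$ with slope $o(1)$. It takes values in $\Delta$, and
\begin{equation}\label{eq:Phi}
\Phi(0)=z,\qquad\Phi'=Z\circ\Phi,\qquad\Phi(\zeta)=\Phi(\zeta')\iff\zeta-\zeta'\in P\Z .
\end{equation}
In particular $\Phi''/\Phi'=o(1)$. Hence $g\circ\Phi=\Phi+\Phi'=\Phi\circ G$, where $G(\zeta)=\zeta+1+o(1)$ uniformly at distance at least $3$ from the graph.

Let $r$ be small. As $z$ is a density point of $J(f)$, Lemma~\ref{lem:rep} gives a finite set of repelling periodic points that meets every disc of radius $r/2$ centred in $\overline{D(z,2r)}$. For large $j$ we have $|(f^j)'|>2$ on this set, so no such disc lies in $\Delta$. Consequently we can choose $r_*\to0$ so slowly that $\sigma=o(r_*)$ and
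\begin{equation}\label{eq:nodisc}
\Delta\text{ contains no disc of radius $r_*/2$ centred in }\overline{D(z,2r_*)} .
\end{equation}

Put $\varrho(y)=y|\Phi'(\ii y)|$, and let $y_*$ be the least $y\ge1$ at which one of the following holds:
\[
\text{(i) }\ |\Phi(\ii y)-z|=2\varrho(y),\qquad\text{(ii) }\ \varrho(y)=r_*,\qquad\text{(iii) }\ y=|P| .
\]
For bounded $y$, both $|\Phi(\ii y)-z|$ and $\varrho(y)$ are asymptotic to $y\sigma$. So $y_*\to\infty$. By \eqref{eq:Phi}, the maps $\zeta\mapsto(\Phi(y_*\zeta)-z)/\varrho(y_*)$ are injective on discs of diameter less than one. At $\ii$ they have modulus at most $2$ and derivative of modulus $1$. So, along a subsequence, they converge on the upper half-plane to a locally univalent map $\Psi$.

For small $t>0$, the iterates $g^{\lfloor ty_*\rfloor}$, viewed at scale $\varrho(y_*)$ about $z$, converge locally to $\Psi(\Psi^{-1}(\cdot)+t)$. By Lemma~\ref{lem:flat}(a), $\Psi'(\zeta+t)/\Psi'(\zeta)$ is real. Hence $\Psi''/\Psi'$ is a real constant. If this constant were non-zero, $\Psi$ would have an imaginary period, which is incompatible with \eqref{eq:Phi} since $\arg P=o(1)$. So $\Psi$ is affine.

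This excludes (iii), which would give $\Psi$ a period. It also excludes (i), because it shows that the positive function $2\varrho(y)-|\Phi(\ii y)-z|$ is increasing on $[y_*/2,y_*)$. So (ii) holds. But then $\Delta$ contains the disc of radius $r_*/2$ about $\Phi(\ii y_*)\in\overline{D(z,2r_*)}$, contradicting \eqref{eq:nodisc}. This completes the proof of Proposition~\ref{prop:flow}, and so of Theorem~\ref{main}. \qed

\subsection{Proof of Corollary~\ref{c1}}
The Beltrami coefficient $\nu$ of $h$ satisfies \eqref{eq:inv} almost everywhere. If it were non-zero on a subset of $J(f)\cap K(f)$ of positive area, then $\nu/|\nu|$ would give an invariant line field there, contrary to Theorem~\ref{main}. Now let $z\in F(f)\cap K(f)$. Polynomials have no wandering domains \cite{Sul}, and every orbit in a wandering domain of a transcendental entire function is unbounded \cite[Theorem 1.2]{PRW}. So the orbit of $z$ enters a periodic Fatou component. Being bounded, it enters an attracting basin, a parabolic basin or a Siegel disc \cite{Ber}. \qed

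\end{document}
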